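\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,geometry,hyperref}
\setenumerate{label={\normalfont(\roman*)},itemsep=3pt}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{nabel}{Nabelpunktsatz}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\Ao}{A^\circ}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Optimal rigidity of nearly umbilical submanifolds]{Optimal quantitative rigidity\\ of nearly umbilical submanifolds in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\geq 2$ and $n\leq p<\infty$, we prove that the second fundamental form $h$ of any closed, connected, oriented hypersurface $M$ immersed in $\R^{n+1}$ satisfies
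\[
\min_{\lambda\in\R}\|h-\lambda g\|_{L^p(M)}\leq C(n,p)\,\|h^\circ\|_{L^p(M)}\,,
\]
where $h^\circ$ is its trace-free part. For $n=p=2$ this is a theorem of De Lellis and M\"uller. We assume neither convexity nor any a priori bound, and the estimate fails for $p<n$. We also obtain a version in arbitrary codimension. As a consequence, a closed submanifold whose conformally invariant deficit $\|\Ao\|_{L^n}$ is below a dimensional constant shrinks to a round point under mean curvature flow. This answers a question of Liu, Xu, Ye and Zhao.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the quantitative rigidity of round spheres. Throughout, $M$ is a \textit{connected} manifold without boundary, of dimension $n\geq2$, and $f\colon M\to\R^N$, $N>n$, is a smooth immersion. We write $g$ for the induced metric, $A$ for the second fundamental form and $H:=\frac1n\operatorname{tr}_gA$ for the mean curvature vector. The immersion is called \textit{totally umbilical} if
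\begin{equation}\label{eq:umb}
\Ao:=A-g\,H=0\quad\text{on }M\,.
\end{equation}
The solutions of \eqref{eq:umb} are described by one of the oldest results of differential geometry.

\begin{nabel}
If $f$ satisfies \eqref{eq:umb}, then $f(M)$ lies in an affine $n$-plane or in a round $n$-sphere. If moreover $M$ is closed, then $f(M)$ is a round $n$-sphere.
\end{nabel}

The proof rests on the Codazzi equations, which express $\nabla H$ through $\operatorname{div}\Ao$. To make it quantitative, one would need elliptic estimates for these equations on $M$. Their constants, however, depend on the very geometry that one is trying to control.

\subsection{Main results}
We ask whether $\Ao$ alone controls the deviation of $A$ from the second fundamental form of a sphere. The natural \textit{deficit} is
\[
\e(f):=\|\Ao\|_{L^n(M)}\,,
\]
which is invariant under M\"obius transformations of $\R^N$. Our starting point is an estimate for noncompact submanifolds, whose constant does not depend on their geometry.

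\begin{proposition}[Calder\'on--Zygmund inequality]\label{prop:CZ}
Let $n\leq p<\infty$. If $M$ is noncompact, $f$ is proper and $A\in L^p(M)$, then
\[
\|H\|_{L^p(M)}\leq C(n,p)\,\|\Ao\|_{L^p(M)}\,.
\]
\end{proposition}

For a hypersurface with unit normal $\nu$, let $h:=-\langle A,\nu\rangle$ be the scalar second fundamental form and $h^\circ$ its trace-free part. The following is the main result of the paper.

\begin{theorem}[Optimal rigidity]\label{thm:hyp}
Let $n\leq p<\infty$, let $M$ be closed and orientable, and let $f\colon M\to\R^{n+1}$ be an immersion with area $|M|=|\Sp^n|$. Then, for one of the two smooth unit normals,
\begin{equation}\label{eq:hyp}
\|h-g\|_{L^p(M)}\leq C(n,p)\,\|h^\circ\|_{L^p(M)}\,.
\end{equation}
\end{theorem}

The inequality in the abstract follows by scaling. There is a counterpart in higher codimension, with constants independent of $N$.

\begin{theorem}[Arbitrary codimension]\label{thm:codim}
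There is $\e_n>0$, depending only on $n$, with the following property. Let $n\leq p<\infty$, let $M$ be closed, and let $f\colon M\to\R^N$ be an immersion with $|M|=|\Sp^n|$.
\begin{enumerate}
\item There is a measurable unit normal field $\nu$ with $\|A+g\,\nu\|_{L^p}\leq C(n,p)\|\Ao\|_{L^p}$.
\item If $\e(f)\leq\e_n$, there is a round $n$-sphere $S$ of radius one, with centre $x_0$, such that
\[
\|A+g\,(f-x_0)\|_{L^p}+\sup_M\dist(f,S)\leq C(n,p)\,\|\Ao\|_{L^p}\,.
\]
\end{enumerate}
\end{theorem}

We give two applications. Liu, Xu, Ye and Zhao \cite{LXYZ} proved that a closed submanifold flows to a round point if $\Ao$ is small in an integral sense, with a threshold depending on the area and on a supercritical norm of the curvature. They asked whether it is enough that $\e(f)$ be smaller than a constant depending only on $n$. We show that it is.

\begin{corollary}[Convergence of the flow]\label{cor:flow}
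There is $\e_n'>0$ such that, if $M$ is closed and $\e(f)\leq\e_n'$, then the mean curvature flow starting from $f\colon M\to\R^N$ converges to a round point. In particular, $M$ is diffeomorphic to $\Sp^n$.
\end{corollary}

That $M$ is then homeomorphic to $\Sp^n$ is due to Shiohama and Xu \cite{SX}.

The second application concerns the enclosed volume and parametrizations. For $u\colon\Sp^n\to\R^{n+1}$ let $\mathcal D(u):=\fint_{\Sp^n}(|\nabla u|^2/n)^{n/2}$. If $u$ parametrizes a hypersurface of area $|\Sp^n|$, then $\mathcal D(u)\geq1$, with equality exactly when $u$ is conformal.

\begin{corollary}[Volume and parametrizations]\label{cor:vol}
In the setting of Theorem~\ref{thm:hyp}, assume that $\e(f)$ is below a dimensional constant. Then the normalized enclosed volume satisfies
\begin{equation}\label{eq:vol}
\Big|\fint_M\langle f,\nu\rangle-1\Big|\leq C_n\,\e(f)^2\,.
\end{equation}
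Moreover, for every diffeomorphism $\psi\colon\Sp^n\to M$, the map $u:=f\circ\psi$ satisfies
\begin{equation}\label{eq:param}
\inf_{\phi\in\textup{M\"ob}(\Sp^n)}\fint_{\Sp^n}|\nabla u-\nabla\phi|^n\leq C_n\big(\mathcal D(u)-1+\e(f)^2\big)\,.
\end{equation}
\end{corollary}

For $n=2$, estimate \eqref{eq:vol} is due to R\"oger and Sch\"atzle \cite{RS}.

\begin{remark}[Optimality]
Since $|h-g|\geq|h^\circ|$, the linear dependence in \eqref{eq:hyp} cannot be improved. Nor can the restriction $p\geq n$ be removed, as a variant of the examples in \cite{DLM,Perez} shows. Let $\Sigma$ consist of the planes $\{x_{n+1}=\pm1\}$ joined by a smooth compact neck. Invert $\delta\Sigma$ about $e_{n+1}$ and add one point for each end. For small $\delta$ this gives a closed immersed hypersurface, made of two round spheres and a neck of size $\delta$. As $\delta\to0$ we have $\int|h^\circ|^p=O(\delta^{n-p})$, while the mean curvatures of the two spheres tend to $2$ and $-2$.
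\end{remark}

De Lellis and M\"uller \cite{DLM} proved Theorem~\ref{thm:hyp} for $n=p=2$. Their estimate has been used, for instance, to construct foliations of asymptotically flat manifolds \cite{Metzger}, and Lamm and Sch\"atzle \cite{LS} extended it to surfaces of any codimension. The problem in higher dimensions was taken up by Perez \cite{Perez}. He proved \eqref{eq:hyp} for $p>n$, with $g$ replaced by its best multiple and a constant depending on an a priori bound for $\|h\|_{L^p}$. He also obtained estimates for $p\leq n$ in the class of convex hypersurfaces. Gioffr\`e and De Rosa--Gioffr\`e \cite{G,DRG1,DRG2} added $W^{2,p}$-closeness to a sphere and anisotropic versions, again assuming either convexity or a supercritical curvature bound. To our knowledge, the unconditional estimate was open whenever $p\geq n$ and $(n,p)\neq(2,2)$, in particular in the conformally invariant case $p=n\geq3$. The papers \cite{DLM,LS} also construct a good conformal parametrization. For $n\geq3$ such parametrizations do not exist in general, and we do not construct a substitute.

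\subsection{Proof of Proposition \ref{prop:CZ} and relation to the M\"obius group}

\subsubsection{The case $n=2$ and the difficulties for $n>2$}
The proofs in \cite{DLM,LS} rely on the Gauss--Bonnet theorem, on uniformization, and on the Wente-type estimates of M\"uller and \v Sver\'ak \cite{MuS}. These tools are two-dimensional. Moreover, even smallness of $\|A\|_{L^n}$ does not make $M$ locally a graph with controlled Lipschitz constant.

Guerra, Lamy and Zemas \cite{GLZ} faced a similar loss of planar tools in their proof of the optimal stability of the M\"obius group, and our argument has some features in common with theirs. They compare the conformal energy of a map with the integral of its Jacobian, and study the latter through an integer-valued count of preimages. Once the M\"obius invariance has been used to fix a gauge, the Jacobian of the remaining perturbation is the only term that competes with its critical norm, and this term turns out to be harmless.

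\subsubsection{Proof sketch}
We work with the Gauss map, which is weakly conformal wherever $M$ is umbilical. For a hypersurface, $|h|^n\lesssim|h^\circ|^n+|\det h|$, and the integral of $|\det h|$ counts critical points of height functions. The signed count used in \cite{GLZ} is not enough here, so we count according to the Morse index, as in \cite{CL,SX}. At saddle points $|\det h|\lesssim|h^\circ|^n$, and on a connected manifold every local minimum but one is matched by a saddle point.

To reach $p>n$, we slide spheres of radius $1/t$ along lines instead of sliding hyperplanes, which replaces $h$ by $h-tg$. On a noncompact submanifold all the relevant local minima are then matched. The result is a level set inequality, Lemma~\ref{lem:level}, which can be integrated in $t$. Its flat analogue is close to \v Sver\'ak's inequalities for Hessians of fixed index \cite{Sverak}.

\subsection{Quantitative rigidity and the proofs of Theorems \ref{thm:hyp} and \ref{thm:codim}}
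On a closed submanifold, the unmatched minimum accounts for the curvature of one round sphere. We remove it by a choice of M\"obius gauge, namely by inverting about a point $c\in f(M)$. For surfaces this device is classical, cf.\ \cite{LS}. Proposition~\ref{prop:CZ} then says that the mean curvature spheres of $M$ almost pass through $c$. Since $n+2$ points in general position determine a sphere, these spheres are all nearly the same. Thus linear algebra takes the place of the compactness and linearization arguments of \cite{GLZ}. For hypersurfaces a sign remains to be fixed, and for this we use the $BV$ estimate for the local degree, as in \cite[Sections 2.2 and 3]{GLZ}.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} contains preliminary material. Proposition~\ref{prop:CZ} is proved in Section~\ref{sec:CZ}, the two theorems and Corollary~\ref{cor:vol} in Section~\ref{sec:rig}, and Corollary~\ref{cor:flow} in Section~\ref{sec:flow}.

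\subsection{Notation}
We use the following conventions.

\medskip
\noindent\begin{tabular}{@{}l p{0.76\textwidth}}
$|\cdot|$, $\|\cdot\|$ & the Euclidean (Frobenius) norm and the operator norm\\[2pt]
$\|\cdot\|_p$, $\fint$ & the $L^p$-norm and the average for the induced measure on $M$\\[2pt]
$v^\top$, $v^\perp$ & the tangential and normal parts of a vector along $f$\\[2pt]
$P_V$ & the orthogonal projection onto a subspace $V\subset\R^N$\\[2pt]
$d$, $\e$ & the diameter of $f(M)$ in $\R^N$ and the deficit $\e(f)$\\[2pt]
$\omega_k$ & the volume of the unit ball of $\R^k$\\[2pt]
$\lesssim$, $O(\cdot)$, $C$ & constants depend only on $n$, or on $n$ and $p$ when we write $\lesssim_p$
\end{tabular}

\section{Preliminaries}\label{sec:prelim}

\subsection{Linear algebra and calculus on submanifolds}
If $V,W\subset\R^N$ are subspaces of the \textit{same} dimension, then
\begin{equation}\label{eq:gap}
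\|P_V-P_W\|=\max\{\dist(v,W):v\in V,\ |v|=1\}\,,
\end{equation}
since both sides equal the sine of the largest principal angle.

Let $M$ be closed. As $\Delta f=nH$, for every orthogonal projection $P$ and every $c\in\R^N$ we have
\begin{equation}\label{eq:ibp}
\int_M|\nabla(Pf)|^2=-n\int_M\langle P(f-c),H\rangle\,.
\end{equation}
Taking $P$ to be the identity and $c\in f(M)$ gives the first of the inequalities
\begin{equation}\label{eq:lower}
\fint_M|H|\geq\frac1d\,,\qquad\|H\|_n\geq|\Sp^n|^{1/n}\,.
\end{equation}
The second is the Willmore--Chen inequality \cite{Chen}.

For general $M$, let $U$ be the unit normal bundle, with the product of the induced measure on $M$ and the standard measure on the fibres $\Sp^{N-n-1}$. For $(x,\xi)\in U$, let $\kappa_1\leq\dots\leq\kappa_n$ be the eigenvalues of $A_\xi:=\langle A(x),\xi\rangle$, and set
\[
\sigma:=\kappa_n-\kappa_1\leq\sqrt2\,|\Ao_\xi|\,,\qquad\gamma_p:=\int_{\Sp^{N-n-1}}(\xi_1)_+^p\,\mathrm d\xi\,.
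\]
For $p\geq2$ we have
\begin{equation}\label{eq:fibre}
\|\langle H,\xi\rangle_+\|_{L^p(U)}=\gamma_p^{1/p}\|H\|_p\,,\qquad\|\sigma\|_{L^p(U)}\leq2\gamma_p^{1/p}\|\Ao\|_p\,.
\end{equation}
The inequality follows by applying the triangle inequality in $L^{p/2}$ of each fibre to $|\Ao_\xi|^2=\sum_{i,j}\langle\Ao_{ij},\xi\rangle^2$. Finally,
\begin{equation}\label{eq:gamma}
\gamma_n|\Sp^n|=|\Sp^{N-1}|\,.
\end{equation}
Indeed, for the round sphere $\Sp^n\subset\R^N$, the map $(x,\xi)\mapsto\xi$ sends $\{\langle H,\xi\rangle>0\}$ bijectively onto a subset of full measure of $\Sp^{N-1}$, with Jacobian $\langle H,\xi\rangle^n$.

\subsection{On critical points and the local degree}
We need the simplest of the Morse inequalities, in a form that allows noncompact manifolds.

\begin{lemma}\label{lem:morse}
Let $s\colon X\to\R$ be a proper Morse function on a connected manifold without boundary, with $m_1\in\mathbb N\cup\{0,\infty\}$ critical points of index one. Then $s$ has at most $m_1$ local minima which are not global minima. If $X$ is compact, it has at most $m_1+1$ local minima in total.
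\end{lemma}

\begin{proof}
Let $y_1,\dots,y_k$ be local minima which are not global. Choose $y_0\in X$ and a regular value $b$ with $s(y_0)<b<\min_{i\geq1}s(y_i)$. Choose a regular value $b'$ so large that $y_0,\dots,y_k$ lie in one component of $\{s\leq b'\}$. The set $s^{-1}([b,b'])$ is compact. Hence $\{s\leq b'\}/\{s\leq b\}$ has the homotopy type of a finite cell complex, consisting of a base point and one $j$-cell for each critical point of index $j$ in that set \cite[\S3]{Milnor}. One component of this complex has at least $k+1$ vertices, and so at least $k$ edges. Thus $k\leq m_1$. If $X$ is compact, the same count for the cell decomposition of $X$ gives the last claim.
\end{proof}

The next lemma is a version for sphere-valued maps of the argument in \cite[Lemma 2.2 and Proposition 3.2]{GLZ}, which goes back to \cite{Muller}.

\begin{lemma}\label{lem:deg}
Let $M$ be closed and oriented, let $\Omega\subset M$ be open with smooth boundary, and let $u\colon M\to\Sp^n$ be smooth, with $\|\mathrm du\|\leq2$ and Jacobian $Ju$. Then there is $k\in\mathbb Z$ such that
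\[
\Big|\int_\Omega Ju-k\,|\Sp^n|\Big|\lesssim\mathcal H^{n-1}(\partial\Omega)\,.
\]
\end{lemma}

\begin{proof}
For a.e.\ $y\in\Sp^n$ let $D(y):=\sum_{x\in\Omega\cap u^{-1}(y)}\operatorname{sgn}Ju(x)$. By the area formula and Stokes' theorem, $\int_{\Sp^n}D=\int_\Omega Ju$, and $\int_{\Sp^n}D\,\mathrm d\alpha=\int_{\partial\Omega}u^*\alpha$ for every smooth $(n-1)$-form $\alpha$. Hence $D\in BV(\Sp^n;\mathbb Z)$, with total variation at most $2^{n-1}\mathcal H^{n-1}(\partial\Omega)$. Let $k\in\mathbb Z$ be a median of $D$. The coarea formula and the isoperimetric inequality on $\Sp^n$ give $\int_{\Sp^n}|D-k|\lesssim\mathcal H^{n-1}(\partial\Omega)$.
\end{proof}

\subsection{M\"obius transformations}
For $c\in\R^N$ consider, on $M\setminus f^{-1}(c)$, the inverted immersion $f_c:=(f-c)/|f-c|^2$. Define also the normal field
\begin{equation}\label{eq:Q}
Q_c:=|f-c|^2H+2(f-c)^\perp\,.
\end{equation}
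It vanishes at $x$ exactly when $c$ lies on the mean curvature sphere at $x$, that is, the tangent $n$-sphere (or plane) with mean curvature vector $H(x)$.

The inversion pulls back the Euclidean metric to its multiple by $e^{2\phi}$, where $e^{\phi(y)}=|y-c|^{-2}$. Under this conformal change $A$ becomes $A-g\,(\nabla\phi)^\perp$. Therefore the curvatures and the induced measure of $f_c$ are related to those of $f$ by
\begin{equation}\label{eq:inv}
|H_c|=|Q_c|\,,\qquad|\Ao_c|=|f-c|^2|\Ao|\,,\qquad\mathrm d\mu_c=|f-c|^{-2n}\,\mathrm d\mu\,.
\end{equation}

\section{The Calder\'on--Zygmund inequality}\label{sec:CZ}

In this section we prove Proposition~\ref{prop:CZ} and derive two consequences for closed submanifolds. All three results come from the following inequality.

\begin{lemma}[Level set inequality]\label{lem:level}
Let $f$ be proper. Set $\chi:=1$ if $M$ is compact and $\chi:=0$ otherwise. Then, for every $t>0$,
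\begin{equation}\label{eq:level}
\int_U(\kappa_1-t)_+^n\leq2\int_{U\cap\{\kappa_n>t\}}\sigma^n+\chi\,|\Sp^{N-1}|\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $r:=1/t$ and consider the subsets
\[
U^+:=\{\kappa_1>t\}\,,\qquad U^0:=\{\kappa_1<t<\kappa_n\}
\]
of $U$. Fix $z\in\Sp^{N-1}$, let $Z$ be the hyperplane orthogonal to $z$, and write $\pi:=P_Z$. If $M$ is noncompact, we assume that $\pi\circ f$ is unbounded. As $f$ is unbounded, this excludes at most two directions $z$.

\medskip
\textit{Step 1: A family of Morse functions.}
Define
\[
\Phi\colon U\to Z\,,\qquad\Phi(x,\xi):=\pi\big(f(x)+r\xi\big)\,.
\]
The differential of $(x,\xi)\mapsto f(x)+r\xi$ takes values in the hyperplane orthogonal to $\xi$. It acts as $I-rA_\xi$ on horizontal vectors and as multiplication by $r$ on vertical ones. Hence the Jacobian of $\Phi$ is
\begin{equation}\label{eq:jac}
r^{N-1}\,|\langle\xi,z\rangle|\,|\det(A_\xi-tI)|\,.
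\end{equation}
Let $a\in Z$ be a regular value of $\Phi$, and set
\[
G(x,s):=\tfrac12|f(x)-a-sz|^2\,,\qquad X:=\big\{(x,s)\in M\times\R:G(x,s)=\tfrac12r^2\big\}\,.
\]
Since $f$ is proper, the coordinate $s$ is a proper function on $X$. Near points of $X$ where $\nabla_xG\neq0$, the set $X$ is a smooth $n$-manifold on which $s$ has no critical points.

At a point of $X$ where $\nabla_xG=0$, we have $a+sz=f(x)+r\xi$ for a unit normal $\xi$. These points are thus in bijection with $\Phi^{-1}(a)$, and at each of them
\[
\partial_sG=r\langle\xi,z\rangle\,,\qquad\nabla_x^2G=I-rA_\xi\,.
\]
By \eqref{eq:jac} the first quantity is nonzero and the second is invertible. So near such a point $X$ is a smooth graph over $M$, and $s$ has a nondegenerate critical point there, with Hessian
\begin{equation}\label{eq:hess}
\frac{A_\xi-tI}{\langle\xi,z\rangle}\,.
\end{equation}
Thus $s$ is a proper Morse function on the manifold $X$. Since $n\geq2$, its critical points of index one have indefinite Hessian, and so correspond to points of $U^0$.

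\medskip
\textit{Step 2: Counting.}
Call $a$ \textit{exceptional} if $|\pi f-a|<r$ on all of $M$. There are no exceptional points if $M$ is noncompact, and in any case they lie in a ball of radius $r$ in $Z$. We claim that
\begin{equation}\label{eq:count}
\#\big(\Phi^{-1}(a)\cap U^+\cap\{\langle\xi,z\rangle>0\}\big)\leq\#\big(\Phi^{-1}(a)\cap U^0\big)+\mathbf 1_{\{a\text{ exceptional}\}}\,.
\end{equation}
The set $X$ is the union of the graphs, over $\{|\pi f-a|\leq r\}$, of the continuous functions
\[
s_\pm:=\langle f,z\rangle\pm\sqrt{r^2-|\pi f-a|^2}\,.
\]
Let $(x,\xi)$ be a point counted on the left of \eqref{eq:count}. By \eqref{eq:hess} it corresponds to a local minimum of $s$ on $X$, with value
\[
\langle f(x),z\rangle+r\langle\xi,z\rangle=s_+(x)>s_-(x)\,.
\]

Suppose that $a$ is not exceptional. As $M$ is connected, there is a path in $\{|\pi f-a|\leq r\}$ from $x$ to a point where $|\pi f-a|=r$, that is, where $s_+=s_-$. Following this path on the graph of $s_+$ and returning on the graph of $s_-$, we see that $(x,s_+(x))$ and $(x,s_-(x))$ lie in the same component of $X$. So our local minimum is not a global minimum on its component. Applying Lemma~\ref{lem:morse} to each component gives \eqref{eq:count}.

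If $a$ is exceptional, the graph of $s_+$ is a compact component of $X$, and \eqref{eq:count} follows from the last claim of Lemma~\ref{lem:morse}.

\medskip
\textit{Step 3: Integration.}
By Sard's theorem, \eqref{eq:count} holds for a.e.\ $a\in Z$. The area formula and \eqref{eq:jac} yield
\[
\int_{U^+}\langle\xi,z\rangle_+\det(A_\xi-tI)\leq\int_{U^0}|\langle\xi,z\rangle|\,|\det(A_\xi-tI)|+\chi\,\omega_{N-1}\,.
\]
We integrate in $z$, using $\int_{\Sp^{N-1}}\langle\xi,z\rangle_+\,\mathrm dz=\omega_{N-1}$, and find
\[
\int_{U^+}\det(A_\xi-tI)\leq2\int_{U^0}|\det(A_\xi-tI)|+\chi\,|\Sp^{N-1}|\,.
\]
On $U^+$ the determinant is at least $(\kappa_1-t)^n$, while on $U^0$ we have $|\kappa_i-t|\leq\sigma$ for every $i$. This proves \eqref{eq:level}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:CZ}]
Let $I_1:=\|(\kappa_1)_+\|_{L^p(U)}$ and $I_2:=\|\sigma\|_{L^p(U)}$, which are finite by assumption. Since $\langle H,\xi\rangle\leq\kappa_1+\sigma$, by \eqref{eq:fibre} it is enough to show that $I_1\lesssim_pI_2$.

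For $p=n$, let $t\to0$ in \eqref{eq:level}. For $p>n$, multiply \eqref{eq:level} by $t^{p-n-1}$ and integrate over $t>0$. By Fubini's theorem and H\"older's inequality,
\[
I_1^p\lesssim_p\int_U\sigma^n(\kappa_n)_+^{p-n}\leq I_2^n\,(I_1+I_2)^{p-n}\,,
\]
which implies $I_1\lesssim_pI_2$.
\end{proof}

\begin{corollary}\label{cor:closed}
Let $M$ be closed. Then
\begin{equation}\label{eq:upper}
\|H\|_n\leq|\Sp^n|^{1/n}+6\e\,,
\end{equation}
and, for every $c\in f(M)$ and $n\leq p<\infty$,
\begin{equation}\label{eq:Qest}
\|Q_c\|_p\lesssim_pd^2\,\|\Ao\|_p\,.
\end{equation}
\end{corollary}

\begin{proof}
Letting $t\to0$ in \eqref{eq:level} and using $\langle H,\xi\rangle\leq\kappa_1+\sigma$, we get
\[
\|\langle H,\xi\rangle_+\|_{L^n(U)}\leq|\Sp^{N-1}|^{1/n}+3\|\sigma\|_{L^n(U)}\,.
\]
Together with \eqref{eq:fibre} and \eqref{eq:gamma}, this gives \eqref{eq:upper}.

If $c\in f(M)$, the set $f^{-1}(c)$ is finite and nonempty. As $n\geq2$, its complement is connected and noncompact, and $f_c$ is a proper immersion of it. By Taylor expansion near $f^{-1}(c)$, the function $|Q_c|/|f-c|^2$ is bounded. Since $p\geq n$, \eqref{eq:inv} shows that the second fundamental form of $f_c$ is in $L^p(\mu_c)$. Proposition~\ref{prop:CZ} and \eqref{eq:inv} now give
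\[
\int_M|Q_c|^p\,|f-c|^{-2n}\lesssim_p\int_M|\Ao|^p\,|f-c|^{2(p-n)}\,,
\]
and \eqref{eq:Qest} follows because $|f-c|\leq d$.
\end{proof}

\section{Quantitative rigidity}\label{sec:rig}

From now on $M$ is closed. Fix $c_0,c_1\in f(M)$ with $|c_0-c_1|=d$. Every point of $f(M)$ is at distance at least $d/2$ from one of them, so \eqref{eq:Q} gives
\begin{equation}\label{eq:two}
|H|\leq\frac4{d^2}\sum_{i=0}^1\Big(|Q_{c_i}|+2|(f-c_i)^\perp|\Big)\leq\frac{16}d+\frac4{d^2}\big(|Q_{c_0}|+|Q_{c_1}|\big)\,.
\end{equation}

\subsection{Reduction to small deficit}

\begin{lemma}\label{lem:large}
If $|M|=|\Sp^n|$ and $n\leq p<\infty$, then $\|A\|_p\lesssim_p1+\|\Ao\|_p$. Consequently, it is enough to prove Theorems~\ref{thm:hyp} and \ref{thm:codim} when $\e$ is below a dimensional constant.
\end{lemma}

\begin{proof}
H\"older's inequality gives $\e\lesssim_p\|\Ao\|_p$. By \eqref{eq:lower} and \eqref{eq:upper} we have $1/d\lesssim\|H\|_n\lesssim1+\e$. The estimate then follows from \eqref{eq:two} and \eqref{eq:Qest}. If $\e\gtrsim1$, it implies that $\|A+g\,\nu\|_p\lesssim_p\|\Ao\|_p$ for every unit normal field $\nu$.
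\end{proof}

\subsection{Proof of Theorem \ref{thm:codim}}

\begin{proposition}\label{prop:small}
There is $\e_n>0$ such that the following holds if $|M|=|\Sp^n|$ and $\e\leq\e_n$. After a translation, there are a unit $n$-sphere $S$ centred at the origin and a continuous function $\eta\geq0$ on $M$ such that
\begin{gather}
\|\eta\|_p\lesssim_p\|\Ao\|_p\quad\text{for all }n\leq p<\infty\,,\label{eq:eta}\\
|\Ao|+|H+f|+|f^\top|+\big||f|-1\big|\lesssim\eta\quad\text{and}\quad\dist(f,S)\lesssim\e\quad\text{on }M\,.\label{eq:point}
\end{gather}
\end{proposition}

\begin{proof}
Since $\e$ is scale invariant, we are free to rescale. We restore the normalization of the area in the last step.

\medskip
\textit{Step 1: Points in general position.}
Rescale so that $d=1$. By \eqref{eq:lower}, \eqref{eq:two} and \eqref{eq:Qest},
\[
|\Sp^n|^{1/n}\leq16|M|^{1/n}+C\e\,.
\]
Hence $|M|\gtrsim1$ if $\e_n$ is small. It follows that $\fint|Q_c|\lesssim\e$ for every $c\in f(M)$, and that $\fint|H|\lesssim1$.

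Suppose that $f(M)$ lies within distance $\theta\leq1$ of an affine $n$-plane $c+V$, and let $P:=I-P_V$. Then \eqref{eq:ibp} gives $\fint|\nabla(Pf)|^2\lesssim\theta$. By \eqref{eq:gap}, the tangent plane $T$ of $f$ satisfies $\|P_T-P_V\|\leq|\nabla(Pf)|$, and therefore
\[
|(f-c_i)^\perp|\leq|\nabla(Pf)|+2\theta\qquad(i=0,1)\,.
\]
Inserting this into the first inequality of \eqref{eq:two} and using \eqref{eq:lower}, we find
\[
1\leq\fint_M|H|\lesssim\e+\sqrt\theta\,.
\]
So, if $\e_n$ is small, there is $\theta_n>0$ such that for every affine plane of dimension at most $n$, some point of $f(M)$ is at distance at least $\theta_n$ from it.

We can thus choose successively $c_2,\dots,c_{n+1}\in f(M)$, each at distance at least $\theta_n$ from the affine span of all the previous points $c_i$. The vectors $c_i-c_0$, $1\leq i\leq n+1$, have length at most $1$ and Gram determinant at least $\theta_n^{2n}$. Hence $c_0,\dots,c_{n+1}$ span an affine $(n+1)$-plane $E$, and lie on a unique $n$-sphere $S\subset E$, whose radius is between $1/2$ and $C$.

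We translate and rescale so that $S$ is the unit sphere of the linear subspace $E$. Then $d\leq2$, $|f|\leq3$ and $|M|\gtrsim1$. Moreover, every affine map $L\colon E\to\R^N$ satisfies
\begin{equation}\label{eq:affine}
|L(0)|+\|\mathrm dL\|\lesssim\sum_{i=0}^{n+1}|L(c_i)|\,.
\end{equation}

\medskip
\textit{Step 2: Pointwise estimates.}
Let $\eta_0:=\sum_{i=0}^{n+1}|Q_{c_i}|$, which satisfies \eqref{eq:eta} by \eqref{eq:Qest}. Fix a point of $M$, with tangent plane $T$. We claim that there is an orthogonal splitting $E=E'\oplus\R e$, with $|e|=1$, such that at this point
\begin{equation}\label{eq:claim}
|f-e|+|H+e|+\|P_T-P_{E'}\|\lesssim\eta_0\,.
\end{equation}
For $c\in S$, the vector $Q_c$ coincides with the value at $c$ of the affine map
\[
L(c):=(1+|f|^2)H+2f^\perp-2\big(\langle c,f\rangle H+c^\perp\big)\,.
\]
By \eqref{eq:affine},
\begin{equation}\label{eq:lin}
(1+|f|^2)H+2f^\perp=O(\eta_0)\,,\qquad\langle v,f\rangle H+v^\perp=O(\eta_0)\quad\text{for all unit }v\in E\,.
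\end{equation}
Choose an $n$-dimensional subspace $E'\subset E$ orthogonal to $f$, and a unit vector $e\in E$ orthogonal to $E'$ with $\rho:=\langle e,f\rangle\geq0$. For unit $v\in E'$, \eqref{eq:lin} reads $v^\perp=O(\eta_0)$. Thus $\|P_T-P_{E'}\|\lesssim\eta_0$ by \eqref{eq:gap}. As $f$ and $e$ are orthogonal to $E'$, it follows that $f^\perp=f+O(\eta_0)$ and $e^\perp=e+O(\eta_0)$. Now \eqref{eq:lin}, with $v=e$, becomes
\begin{equation}\label{eq:lin2}
H=-\frac{2f}{1+|f|^2}+O(\eta_0)\,,\qquad e=\frac{2\rho f}{1+|f|^2}+O(\eta_0)\,.
\end{equation}
Taking the inner product of the second relation with $e$ gives $2\rho^2=1+|f|^2+O(\eta_0)$. Multiplying the same relation by $\rho$ then gives $\rho e=f+O(\eta_0)$. Hence $|f|^2=\rho^2+O(\eta_0)$, so that $\rho=1+O(\eta_0)$ and $f=e+O(\eta_0)$. The first relation in \eqref{eq:lin2} yields $H=-e+O(\eta_0)$, and \eqref{eq:claim} is proved. In particular,
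\begin{equation}\label{eq:point0}
|H+f|+|f^\top|+\big||f|-1\big|+\big||H|-1\big|\lesssim\eta_0\quad\text{on }M\,.
\end{equation}

\medskip
\textit{Step 3: Uniform closeness.}
Let $c\in f(M)$. By \eqref{eq:Qest} and since $|M|\gtrsim1$, there is a point of $M$ at which $\eta_0+|Q_c|\lesssim\e$. At that point, \eqref{eq:claim} gives
\[
Q_c=-|e-c|^2e+2(I-P_{E'})(e-c)+O(\e)=(1-|c|^2)\,e-2(c-P_Ec)+O(\e)\,.
\]
The two terms on the right are orthogonal, so each of them is $O(\e)$. Hence $\dist(c,S)\lesssim\e$.

\medskip
\textit{Step 4: The area.}
By \eqref{eq:point0} we have $\|H\|_n=|M|^{1/n}+O(\e)$. By \eqref{eq:lower} and \eqref{eq:upper} we also have $\|H\|_n=|\Sp^n|^{1/n}+O(\e)$. So the normalization $|M|=|\Sp^n|$ is restored by multiplying $f$ by a factor $1+O(\e)$. The rescaled immersion satisfies \eqref{eq:point} with $\eta:=\eta_0+|\Ao|+\e$. Since $\e\lesssim_p\|\Ao\|_p$, this function satisfies \eqref{eq:eta}.
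\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:codim}]
Part (ii) follows from Proposition~\ref{prop:small}, as $A+gf=\Ao+g(H+f)$. For (i), by Lemma~\ref{lem:large} we may assume that $\e\leq\e_n$. Choose a measurable unit normal $\nu$ with $H=-|H|\nu$. Then $|A+g\,\nu|\lesssim|\Ao|+||H|-1|\lesssim\eta$, and we conclude by \eqref{eq:eta}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hyp}}
For hypersurfaces, we now know that $h$ is close to $g$ or to $-g$ at most points. It remains to show that one of the two alternatives is negligible.

\begin{proof}[Proof of Theorem \ref{thm:hyp}]
By Lemma~\ref{lem:large} we may assume that $\e$ is small, and we translate as in Proposition~\ref{prop:small}. Let $\nu$ be a smooth unit normal and $\varphi:=\langle f,\nu\rangle$. By \eqref{eq:point},
\begin{equation}\label{eq:phi}
\big||\varphi|-1\big|\lesssim\eta\,,\qquad|h-g|\lesssim\eta+|\varphi-1|\,,\qquad|\nabla\varphi|\leq|A||f|\lesssim1+\eta\,.
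\end{equation}
In particular $\eta\gtrsim1$ on $B:=\{|\varphi|\leq1/2\}$, and therefore
\begin{equation}\label{eq:beta}
\beta:=|B|+\int_B|\nabla\varphi|\quad\text{satisfies}\quad\beta\lesssim\e^n\quad\text{and}\quad\beta\lesssim_p\|\Ao\|_p^p\,.
\end{equation}
By the coarea formula, $\varphi$ has a regular value $\tau\in(-1/2,1/2)$ with $\mathcal H^{n-1}(\{\varphi=\tau\})\leq\beta$. Changing the signs of $\nu$ and $\tau$ if necessary, we may assume that $\Omega:=\{\varphi<\tau\}$ has area at most $|\Sp^n|/2$.

Since $|f|=1+O(\e)$, the map $u:=f/|f|$ is smooth and $\|\mathrm du\|\leq2$. For the orientation induced by $\nu$, its Jacobian is
\[
Ju=\frac{\varphi}{|f|^{n+1}}\,,\qquad\text{so that}\qquad|Ju|\leq\frac54\ \text{ on }M\,,\qquad Ju\leq-\frac14\ \text{ on }\Omega\setminus B\,.
\]
By Lemma~\ref{lem:deg}, $\int_\Omega Ju$ is within $C\beta$ of an integer multiple of $|\Sp^n|$. As $|\int_\Omega Ju|\leq\frac58|\Sp^n|$ and $\beta$ is small, this integer is zero. It follows that $\frac14|\Omega\setminus B|\leq C\beta+\frac54|B|$, that is,
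\begin{equation}\label{eq:bad}
|\Omega\cup B|\lesssim\beta\,.
\end{equation}
Outside $\Omega\cup B$ we have $\varphi>1/2$, hence $|\varphi-1|\lesssim\eta$. On $\Omega\cup B$ we have $|\varphi-1|\leq3$. Estimate \eqref{eq:hyp} now follows from \eqref{eq:eta} and \eqref{eq:phi}--\eqref{eq:bad}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vol}]
We keep the notation of the previous proof. The translation does not affect $\fint\varphi$, because $\int_M\nu=0$. Outside $\Omega\cup B$ we have
\[
0\leq|f|-\varphi=\frac{|f^\top|^2}{|f|+\varphi}\lesssim\eta^2\,.
\]
Together with \eqref{eq:beta} and \eqref{eq:bad}, this gives $\fint(|f|-\varphi)\lesssim\e^2$. Since $|f|=1+O(\e)$, the degree of $f/|f|$ equals
\[
\fint_M\frac{\varphi}{|f|^{n+1}}=\fint_M|f|^{-n}+O(\e^2)=1-n\fint_M(|f|-1)+O(\e^2)\,.
\]
Being an integer, it equals $1$. Hence $\fint|f|=1+O(\e^2)$, and \eqref{eq:vol} follows.

Now let $u=f\circ\psi$ and $\mathcal V:=\fint_M\varphi$. In our notation, the main theorem of \cite{GLZ} states that
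\[
\inf_{\phi\in\textup{M\"ob}(\Sp^n)}\fint_{\Sp^n}\big|\mathcal V^{-\frac1{n+1}}\nabla u-\nabla\phi\big|^n\lesssim\frac{\mathcal D(u)^{\frac{n+1}n}}{\mathcal V}-1\,.
\]
If $\mathcal D(u)\leq2$, this and \eqref{eq:vol} give \eqref{eq:param}. If $\mathcal D(u)>2$, then \eqref{eq:param} follows from the triangle inequality.
\end{proof}

\section{Mean curvature flow with small deficit}\label{sec:flow}

\subsection{Some facts about the flow}
We recall what we need from Andrews and Baker \cite{AB}. The flow $\partial_tf=nH$ has a smooth solution on a maximal interval $[0,T)$, the induced measure is nonincreasing, and $\max|A|\to\infty$ as $t\to T$. Let $A_\alpha$ be the components of $A$ in an orthonormal normal frame. The evolution equations of $|A|^2$ and $|H|^2$ can be written as
\begin{align*}
(\partial_t-\Delta)|A|^2&=-2|\nabla A|^2+2\sum_{\alpha,\beta}\Big(\langle A_\alpha,A_\beta\rangle^2+\big|[\Ao_\alpha,\Ao_\beta]\big|^2\Big)\,,\\
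(\partial_t-\Delta)|\Ao|^2&=-2|\nabla\Ao|^2+2\sum_{\alpha,\beta}\Big(\langle A_\alpha,A_\beta\rangle\langle\Ao_\alpha,\Ao_\beta\rangle+\big|[\Ao_\alpha,\Ao_\beta]\big|^2\Big)\,.
\end{align*}
The two sums are at most $5|A|^4$ and $5|A|^2|\Ao|^2$. By Kato's inequality,
\begin{equation}\label{eq:evol}
(\partial_t-\Delta)|A|\leq5|A|^3\,,\qquad(\partial_t-\Delta)|\Ao|\leq5|A|^2|\Ao|\,,
\end{equation}
wherever $|A|$, respectively $|\Ao|$, is positive. One also has $(\partial_t-\Delta)|\nabla A|^2\leq C|A|^2|\nabla A|^2$. The maximum principle for $(t-t_1/2)|\nabla A|^2+C'|A|^2$, with $C'$ large, then shows that
\begin{equation}\label{eq:bern}
|A|^2\leq2/t_1\ \text{ on }[t_1/2,t_1]\quad\implies\quad|\nabla A|\lesssim1/t_1\ \text{ at time }t_1\,.
\end{equation}
Finally, the main theorem of \cite{AB}, which extends that of Huisken \cite{Huisken}, asserts that the flow converges to a round point if at some time
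\begin{equation}\label{eq:pinch}
H\neq0\quad\text{and}\quad|A|^2\leq\min\Big\{\frac4{3n},\frac1{n-1}\Big\}\,|nH|^2\quad\text{on }M\,.
\end{equation}

We also use two properties of a fixed closed submanifold. First, the Michael--Simon inequality $\|\zeta\|_{n/(n-1)}\lesssim\int(|\nabla\zeta|+|H||\zeta|)$ of \cite{MiS} implies, for Lipschitz $\zeta\geq0$,
\begin{equation}\label{eq:GN}
\int_M\zeta^{2+\frac4n}\lesssim\Big(\int_M\zeta^2\Big)^{\frac2n}\int_M\big(|\nabla\zeta|^2+|H|^2\zeta^2\big)\,.
\end{equation}
To see this, apply it to $\zeta^2$ if $n=2$ and to $\zeta^{2(n-1)/(n-2)}$ if $n\geq3$, and use H\"older's inequality. Second, if $|A|\leq\Lambda$, then $M$ is locally a graph of small slope at a scale comparable to $1/\Lambda$. Hence its intrinsic balls satisfy
\begin{equation}\label{eq:balls}
|B_\rho(x)|\gtrsim\rho^n\quad\text{for }0<\rho\leq1/\Lambda\,.
\end{equation}

\subsection{Proof of Corollary \ref{cor:flow}}
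Theorem~\ref{thm:codim} splits the initial curvature into a bounded part and a part which is small in $L^n$. From there we run a smoothing argument of a familiar kind, cf.\ \cite{Yang,LXYZ}.

\begin{proof}[Proof of Corollary \ref{cor:flow}]
Rescale so that initially $|M|=|\Sp^n|$, and let $\e$ be the initial deficit. Set
\[
t_0:=\frac1{80n}\,,\qquad K(t):=\Big(\frac1n-40t\Big)^{-1/2},\qquad w:=(|A|-K)_+\,,\qquad v:=|\Ao|\,.
\]
On $[0,t_0]$ we have $K'=20K^3$ and $\sqrt n\leq K\leq\sqrt{2n}$. We work on the interval $\mathcal I:=[0,t_0]\cap[0,T)$.

\medskip
\textit{Step 1: The critical norms stay small.}
By \eqref{eq:evol}, on the sets $\{w>0\}$ and $\{v>0\}$ respectively,
\[
(\partial_t-\Delta)w\leq5(w+K)^3-20K^3\leq20w^3\,,\qquad(\partial_t-\Delta)v\leq10(w^2+2n)\,v\,.
\]
Define
\[
Y:=\int_M(w^n+v^n)\,,\quad W:=\int_M(w^{n+2}+v^{n+2})\,,\quad F:=\int_M\big(|\nabla w^{n/2}|^2+|\nabla v^{n/2}|^2\big)\,.
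\]
We test the two inequalities with $(w-\delta)_+^{n-1}$ and $(v-\delta)_+^{n-1}$ and let $\delta\to0$. Since the induced measure is nonincreasing, Young's inequality gives, in the sense of distributions in $t$,
\[
Y'+2F\leq C(W+Y)\,.
\]
On the other hand, \eqref{eq:GN} with $\zeta=w^{n/2}$ and $\zeta=v^{n/2}$, together with $|H|^2\lesssim1+w^2$, gives
\[
W\lesssim Y^{2/n}(F+W+Y)\,.
\]
Hence $Y'\leq CY$ as long as $Y$ is below a dimensional constant. At $t=0$ we have $w\leq|A+g\,\nu|$ for any unit normal $\nu$, so Theorem~\ref{thm:codim}(i) gives $Y(0)\lesssim\e^n$. For small $\e$, a continuity argument yields
\begin{equation}\label{eq:Y}
Y(t)\lesssim\e^n\quad\text{for all }t\in\mathcal I\,.
\end{equation}

\medskip
\textit{Step 2: A curvature bound.}
We claim that $t|A|^2<1$ on $\mathcal I$. Otherwise there is a first time $t_1>0$ at which $|A|=\Lambda:=t_1^{-1/2}$ at some point $x_1$. By \eqref{eq:bern}, at that time $|A|\geq\Lambda/2$ on a ball about $x_1$ of radius comparable to $1/\Lambda$. Since $\Lambda\geq\sqrt{80n}\geq4K$, on this ball $w\geq\Lambda/4$. By \eqref{eq:balls} we get $Y(t_1)\gtrsim1$, which contradicts \eqref{eq:Y} if $\e$ is small. The claim follows, and in particular $T>t_0$.

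\medskip
\textit{Step 3: Pinching.}
At time $t_0$ we have $|A|+|\nabla A|\lesssim1$, by Step 2 and \eqref{eq:bern}. Let $R\leq1$ be such that the area at that time is $R^n|\Sp^n|$. By \eqref{eq:Y} and Theorem~\ref{thm:codim}(i) with $p=n$, which is scale invariant,
\[
\|\Ao\|_n+\big\||H|-R^{-1}\big\|_n\lesssim\e\,.
\]
The functions $|\Ao|$ and $|H|-R^{-1}$ are $C$-Lipschitz, so \eqref{eq:balls} shows that they are uniformly $O(\sqrt\e)$. For small $\e$ we conclude that
\[
|H|\geq\frac12\,,\qquad|A|^2=n|H|^2+|\Ao|^2\leq\Big(\frac1n+C\e\Big)|nH|^2\,.
\]
Thus \eqref{eq:pinch} holds at time $t_0$, and the flow converges to a round point.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} B.~Andrews and C.~Baker. Mean curvature flow of pinched submanifolds to spheres. \emph{J. Differential Geom.}, 85:357--395, 2010.

\bibitem{Chen} B.-Y.~Chen. On the total curvature of immersed manifolds, I. \emph{Amer. J. Math.}, 93:148--162, 1971.

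\bibitem{CL} S.-S.~Chern and R.~K.~Lashof. On the total curvature of immersed manifolds, II. \emph{Michigan Math. J.}, 5:5--12, 1958.

\bibitem{DLM} C.~De~Lellis and S.~M\"uller. Optimal rigidity estimates for nearly umbilical surfaces. \emph{J. Differential Geom.}, 69:75--110, 2005.

\bibitem{DRG1} A.~De~Rosa and S.~Gioffr\`e. Quantitative stability for anisotropic nearly umbilical hypersurfaces. \emph{J. Geom. Anal.}, 29:2318--2346, 2019.

\bibitem{DRG2} A.~De~Rosa and S.~Gioffr\`e. Absence of bubbling phenomena for non-convex anisotropic nearly umbilical and quasi-Einstein hypersurfaces. \emph{J. Reine Angew. Math.}, 780:1--40, 2021.

\bibitem{G} S.~Gioffr\`e. A $W^{2,p}$-estimate for nearly umbilical hypersurfaces. Preprint, 2016.

\bibitem{GLZ} A.~Guerra, X.~Lamy, and K.~Zemas. Optimal quantitative stability of the M\"obius group of the sphere in all dimensions. arXiv:2401.06593, 2024.

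\bibitem{Huisken} G.~Huisken. Flow by mean curvature of convex surfaces into spheres. \emph{J. Differential Geom.}, 20:237--266, 1984.

\bibitem{LS} T.~Lamm and R.~M.~Sch\"atzle. Optimal rigidity estimates for nearly umbilical surfaces in arbitrary codimension. \emph{Geom. Funct. Anal.}, 24:2029--2062, 2014.

\bibitem{LXYZ} K.~Liu, H.~Xu, F.~Ye, and E.~Zhao. The extension and convergence of mean curvature flow in higher codimension. \emph{Trans. Amer. Math. Soc.}, 370:2231--2262, 2018.

\bibitem{Metzger} J.~Metzger. Foliations of asymptotically flat 3-manifolds by 2-surfaces of prescribed mean curvature. \emph{J. Differential Geom.}, 77:201--236, 2007.

\bibitem{MiS} J.~H.~Michael and L.~M.~Simon. Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$. \emph{Comm. Pure Appl. Math.}, 26:361--379, 1973.

\bibitem{Milnor} J.~Milnor. \emph{Morse Theory}. Princeton University Press, 1963.

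\bibitem{Muller} S.~M\"uller. Higher integrability of determinants and weak convergence in $L^1$. \emph{J. Reine Angew. Math.}, 412:20--34, 1990.

\bibitem{MuS} S.~M\"uller and V.~\v Sver\'ak. On surfaces of finite total curvature. \emph{J. Differential Geom.}, 42:229--258, 1995.

\bibitem{Perez} D.~Perez. \emph{On nearly umbilical hypersurfaces}. PhD thesis, Universit\"at Z\"urich, 2011.

\bibitem{RS} M.~R\"oger and R.~Sch\"atzle. Control of the isoperimetric deficit by the Willmore deficit. \emph{Analysis (Munich)}, 32:1--7, 2012.

\bibitem{SX} K.~Shiohama and H.~Xu. Rigidity and sphere theorems for submanifolds, I and II. \emph{Kyushu J. Math.}, 48:291--306, 1994, and 54:103--109, 2000.

\bibitem{Sverak} V.~\v Sver\'ak. New examples of quasiconvex functions. \emph{Arch. Rational Mech. Anal.}, 119:293--300, 1992.

\bibitem{Yang} D.~Yang. Convergence of Riemannian manifolds with integral bounds on curvature, I. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 25:77--105, 1992.

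\end{thebibliography}

\end{document}
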